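\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Cantor Spectrum for the Weakly Coupled Quasi-Periodic\\
Mathieu Equation at Every Irrational Frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

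\begin{document}
\maketitle

\begin{abstract}
Let $H_\lambda=-d^2/dx^2+\lambda(a\cos x+b\cos\omega x)$ with $ab\ne0$. The
continuum form of the Ten Martini problem asks whether the spectrum is a
Cantor set whenever $\omega$ is irrational. We prove this for every
irrational $\omega$ and all small $\lambda$ outside a countable set. For
large $\lambda$ outside a countable set, we prove it at high energies. If
$\omega$ is transcendental, the same holds for every nonperiodic
trigonometric polynomial with basic frequencies $1$ and $\omega$. The proof
shows that a local integral of the Lyapunov exponent is analytic in
$\lambda$. Congruences modulo large primes then show that it is not
identically zero.
\end{abstract}

\section{Introduction}

Let $\omega$ be irrational, let $\T=\R/2\pi\Z$, and let
\[
  V(\theta)=\sum_{n\in\Z^2\setminus\{0\}}v_ne^{in\cdot\theta}
\]
be a real trigonometric polynomial on $\T^2$. For real $\lambda$, the
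spectrum $\Sigma_\lambda$ of
\begin{equation}
  H_\lambda=-\frac{d^2}{dx^2}+\lambda V(\theta_1+x,\theta_2+\omega x)
  \label{eq:H}
\end{equation}
on $L^2(\R)$ does not depend on $\theta$. We call $n$ a \emph{mode} of $V$
if $v_n\ne0$, and we write
\[
  \xi_n=n_1+\omega n_2,\qquad |n|=|n_1|+|n_2|.
\]
We assume that the modes span $\R^2$, which means that the potential is not
periodic in $x$. Their convex hull is then a symmetric polygon with the
origin in its interior. The line $n_1+\omega n_2=0$ crosses two opposite
edges at interior points. We fix one of them, denote it by $F$, and call it
the \emph{resonant edge}.

The basic example is the quasi-periodic Mathieu equation, for which
\begin{equation}
  V(\theta)=a\cos\theta_1+b\cos\theta_2,\qquad ab\ne0.
  \label{eq:Mathieu}
\end{equation}
A gap can open at each rotation number $|\xi_n|/2$, and these numbers are
dense in $(0,\infty)$. The continuum form of the Ten Martini problem asks
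whether, for every irrational $\omega$, enough gaps do open to make
$\Sigma_\lambda$ a Cantor set. Here a Cantor set is a closed nowhere dense
set without isolated points; it may be unbounded.

\paragraph{Background and related work.}
For the almost Mathieu operator on $\Z$, the Ten Martini problem was solved
by Puig for Diophantine frequencies and noncritical coupling \cite{Puig},
and by Avila and Jitomirskaya in general \cite{AJ}. Ge, Jitomirskaya, and
You extended the result to an open class of analytic lattice potentials
\cite{GJY}. These proofs use simplicity of eigenvalues of the Aubry dual.
The dual of \eqref{eq:H} acts on $\Z^2$, where the Wronskian argument for
simplicity does not apply.

In the continuum, Johnson and Moser labelled the gaps \cite{JM}. For
Diophantine frequencies, Dinaburg and Sinai \cite{DS}, Moser and P\"oschel
\cite{MP}, and Eliasson \cite{Eliasson} developed the reducibility theory
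at small coupling and at high energy, and Eliasson obtained Cantor spectrum
for generic small analytic potentials. Generic results of this kind give no
information about a prescribed trigonometric polynomial. Avila, Fayad, and
Krikorian \cite{AFK} and Hou and You \cite{HY} showed that reducibility to
rotations needs no arithmetic condition on $\omega$. Their theorems do not
decide whether gaps are open.

The closest results are due to Broer, Puig, and Sim\'o. For sums of cosines
such as \eqref{eq:Mathieu}, they found the leading power of $\lambda$ in
each gap length, for Diophantine frequencies outside a null set
\cite{BPS}. Puig and Sim\'o proved that, for Diophantine frequencies, the
gap edges are analytic in small $\lambda$ \cite{PS}. Together these results
open all gaps for almost every $\omega$ and all but countably many small
$\lambda$. We keep their strategy of combining analyticity with one nonzero
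Taylor coefficient, and remove the frequency restriction from both steps.
To our knowledge, Cantor spectrum at every irrational frequency was not
previously known for any family \eqref{eq:H}, even with exceptional
couplings allowed.

\begin{theorem}[Main result]
\label{thm:main}
Let $V$ be as above. There are $c,C>0$, depending only on $V$, with the
following property. Let $\omega$ be irrational, and suppose that
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item $\omega$ is transcendental, or
\item the only modes on the resonant edge are its two endpoints.
\end{enumerate}
Then there is a countable set $\cE\subset\R$ such that, for every real
$\lambda\notin\cE$,
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item $\Sigma_\lambda$ is a Cantor set if $|\lambda|<c$;
\item $\Sigma_\lambda\cap(C\lambda^2,\infty)$ is nowhere dense.
\end{enumerate}
In particular, for the quasi-periodic Mathieu equation \eqref{eq:Mathieu}
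these conclusions hold at every irrational $\omega$.
\end{theorem}

\begin{remark}
The theorem is not a solution for all parameters. We do not prove that
$\cE=\{0\}$, we do not treat low energies at large coupling, and we do not
claim that every labelled gap is open. For analytic potentials that are not
trigonometric polynomials, nonzero exceptional couplings do occur, as the
finite-gap potentials show.
\end{remark}

The two steps meet different obstacles. At Liouville frequencies,
analyticity of individual gap edges is not available. We use instead the
integral of the Lyapunov exponent between two energies whose rotation
numbers are fixed and nonresonant. For periodic potentials this is, up to a
constant factor, a sum of Flaschka--McLaughlin actions \cite{FM}, whose
analyticity is proved by contour integration \cite{KP}. The second obstacle
is cancellation. The relevant Taylor coefficients are sums of terms of both
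signs, and they might vanish at a given frequency. We show that
sufficiently many of them are nonzero by reducing modulo a prime.

\paragraph{Statement of AI use.}
The proofs and the text of this paper were produced by an AI system.

\section{The Johnson--Moser quasi-momentum and the Hou--You theorem}

\subsection{The Riccati equation and the quasi-momentum}

Write $\partial=\partial_{\theta_1}+\omega\partial_{\theta_2}$, and let
$[f]$ be the mean of $f$ over $\T^2$. If a function $m$ on $\T^2$ solves
\begin{equation}
  \partial m+m^2=\lambda V-E,
  \label{eq:Riccati}
\end{equation}
then
\begin{equation}
  \psi(x)=\exp\int_0^xm(\theta_1+x',\theta_2+\omega x')\,dx'
  \label{eq:psi}
\end{equation}
solves $H_\lambda\psi=E\psi$.

Let $E,\lambda\in\CC$ satisfy $\Im E>|\Im\lambda|\,\|V\|_\infty$. By a
Neumann series, $E$ lies in the resolvent set of the Dirichlet operator on
$(0,\infty)$. Hence there is a unique solution $\psi\in L^2(0,\infty)$ with
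$\psi(0)=1$. The Weyl function $m_+=\psi'(0)$ is continuous in $\theta$,
and it is holomorphic and locally bounded in $(E,\lambda)$, uniformly in
$\theta$. The \emph{quasi-momentum}
\[
  K(E,\lambda)=-i[m_+]
\]
is therefore holomorphic in this region.

Let $L$ be the Lyapunov exponent and $\rho$ the rotation number, normalized
so that $\rho=\sqrt E$ when $\lambda=0$ and $E>0$. For real $\lambda$ we
use the following facts.
\begin{enumerate}[label=(F\arabic*)]
\item On the upper half-plane $\CC_+$, the function $K(\cdot,\lambda)$ is
injective, and $\Im K=L>0$.
\item It extends continuously to the closed half-plane, and $K=\rho+iL$ on
$\R$.
\item The function $\rho\ge0$ is continuous and nondecreasing in $E$. It is
locally constant exactly on $\R\setminus\Sigma_\lambda$, and there
$2\rho\in\Z+\omega\Z$.
\item One has $(E-|\lambda|\|V\|_\infty)_+\le\rho^2\le
(E+|\lambda|\|V\|_\infty)_+$.
\end{enumerate}
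Fact (F4) is Sturm comparison. The others are in \cite{JM}, apart from the
continuity of $L$. That follows, by passing to the transfer matrix over
$0\le x\le2\pi$, from the continuity of the Lyapunov exponent of analytic
cocycles over an irrational rotation \cite{BJ,AJS}.

\begin{lemma}[Recognition of the Weyl function]
\label{lem:Weyl}
Let $\lambda$ be real and $E$ complex. Suppose that $m\in C^1(\T^2)$ solves
\eqref{eq:Riccati}, that $\Im m>0$, and that $[m]=ik$ with $\Im k>0$. Then
$E\in\CC_+$, $m=m_+$, and $K(E,\lambda)=k$.
\end{lemma}

\begin{proof}
Since $[\Re m]<0$, unique ergodicity shows that \eqref{eq:psi} and its
derivative decay exponentially as $x\to+\infty$. Integration by parts gives
$\Im m(\theta)=\Im E\int_0^\infty|\psi|^2\,dx$. Thus $E\in\CC_+$, and
$\psi$ is the Weyl solution.
\end{proof}

\subsection{Nonresonant rotation numbers}

Call $k>0$ \emph{nonresonant} if, for some $\kappa>0$,
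\begin{equation}
  |2k+\xi_n|\ge\kappa(1+|n|)^{-3}\qquad(n\in\Z^2).
  \label{eq:nonresonant}
\end{equation}
Whatever $\omega$ is, almost every $k>0$ is nonresonant. For such $k$ and
real $\lambda$, (F3) and (F4) give a unique energy with rotation number
$k$. We denote it by $E(k,\lambda)$.

The next theorem was proved by Hou and You for linear flows \cite{HY}. It
passes to cocycles by the embedding theorem of You and Zhou \cite{YZ}.

\begin{theorem}[Hou--You]
\label{thm:HY}
For every compact set $\mathcal C\subset\mathrm{SL}(2,\R)$ there is
$\eps_0>0$ such that the following holds for all irrational $\omega$. Let
$A:\T\to\mathrm{SL}(2,\R)$ extend holomorphically to $|\Im\vartheta|<1$ and
be $\eps_0$-close there to a constant in $\mathcal C$. Suppose that the
fibered rotation number $\varrho$ of $A$ over
$\vartheta\mapsto\vartheta+2\pi\omega$ satisfies
\[
  \operatorname{dist}(2\varrho-l\omega,\Z)\ge\kappa(1+|l|)^{-\tau}
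  \qquad(l\in\Z)
\]
for some $\kappa,\tau>0$. Then $A$ is real-analytically conjugate to a
cocycle of rotations.
\end{theorem}

\begin{proposition}[Solutions at real energies]
\label{prop:real}
There is $c=c(V)>0$ such that the following holds. If $k$ is nonresonant,
$\lambda$ is real, and $|\lambda|<c\max(1,k)$, then \eqref{eq:Riccati} with
$E=E(k,\lambda)$ has a real-analytic solution $m:\T^2\to\CC_+$. It
satisfies $[m]=ik$, and $L=0$ at this energy.
\end{proposition}

\begin{proof}
Put $k'=\max(1,k)$. The vector $Y=(\psi'/k',\psi)^{T}$ solves
\[
  Y'=\begin{pmatrix}0&-k^2/k'\\ k'&0\end{pmatrix}Y
  +\frac{\lambda V+k^2-E}{k'}\begin{pmatrix}0&1\\0&0\end{pmatrix}Y.
\]
The propagators of the first term are bounded for $|x|\le2\pi$, uniformly
in $k>0$. By (F4), the second coefficient is $O(|\lambda|/k')$ for real
$\theta_1$ and $|\Im\theta_2|\le1$. Take $\theta_1=0$ and consider the
transfer matrix over $[0,2\pi]$ as a function of $\theta_2$. Its fibered
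rotation number is $\pm k$ modulo one. If $c$ is small,
Theorem~\ref{thm:HY} applies to it.

Rotations fix the point $i$, so the conjugacy gives an invariant
real-analytic section for the M\"obius action on $\CC_+$. Transporting this
section along the flow and multiplying by $k'$ gives $m$. For the solution
\eqref{eq:psi}, the Wronskian shows that $|\psi|^2\Im m$ is constant in
$x$. Hence $\psi$ and $\bar\psi$ are independent and are bounded above and
away from zero. It follows that $L=0$ and $[\Re m]=0$. The argument of
$\psi$ increases at the mean rate $[\Im m]$. Counting zeros of $\Re\psi$
gives $[\Im m]=k$.
\end{proof}

\section{Construction of solutions at complex coupling}

We now continue the solution of Proposition~\ref{prop:real} to complex
$\lambda$ while prescribing its mean. As in \cite{AFK,HY}, the scales of
the iteration follow the continued fraction of $\omega$. Let $\cW_h$ be the
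Banach algebra of functions on $\T^2$ with norm
\[
  \|f\|_h=\sum_n|f_n|e^{h|n|}.
\]

\subsection{Choice of scales}

Fix a nonresonant $k_*$ and a constant $M\ge1$. Let $p_j/q_j$ be the
convergents of $\omega$. The $q_j$ grow at least exponentially, and
\begin{equation}
  |q_j\omega-p_j|\le\frac1{q_{j+1}},\qquad
  |\xi_n|\ge\frac1{2q_j}\quad(0<|n|<q_j).
  \label{eq:cf}
\end{equation}
Define
\begin{equation}
\begin{gathered}
  \sigma_j=j^{-2},\qquad T_j=\max(q_j^2,\,q_{j+1}q_j^{-4}),\qquad
  \Phi_j=4M\bigl(q_{j-1}+q_je^{-\sigma_jq_{j-1}}\bigr),\\
  B_j=4q_j^7e^{2\Phi_j},\qquad \eta_j=4e^{2\Phi_j-\sigma_jT_j}.
\end{gathered}
\label{eq:scales}
\end{equation}

\begin{lemma}[Scale estimates]
\label{lem:scales}
For all large $j$, one has $|2k_*+\xi_n|\ge q_j^{-7}$ whenever
$|n|\le T_j$. Moreover, $B_{j+1}^2\eta_j\to0$.
\end{lemma}

\begin{proof}
For $|n|\le q_j^2$ the first claim follows from \eqref{eq:nonresonant}.
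Suppose that $q_j^2<|n|\le q_{j+1}q_j^{-4}$, and write
$n=n'+l(-p_j,q_j)$ with $0\le n_2'<q_j$. Then $|l|\le2|n|/q_j$, so
$|\xi_n-\xi_{n'}|\le2q_j^{-5}$. Either $|2k_*+\xi_{n'}|\ge1$ or
$|n'|=O(q_j)$. In both cases $|2k_*+\xi_{n'}|$ is at least a fixed multiple
of $q_j^{-3}$, which proves the first claim.

For the second claim, note that
\[
  \Phi_j\le8Mq_j,\qquad
  \Phi_{j+1}\le4M\bigl(q_j+T_jq_j^4e^{-\sigma_{j+1}q_j}\bigr),\qquad
  \log q_{j+1}\le3\log T_j.
\]
Since $T_j\ge q_j^2$ and $q_j$ grows at least exponentially, each
right-hand side is $o(\sigma_jT_j)$, and $\sigma_jT_j\to\infty$.
\end{proof}

\subsection{One correction step}

\begin{lemma}[Correction at one scale]
\label{lem:step}
Let $j$ be sufficiently large and $h>2\sigma_j$. Suppose that
$m,R\in\cW_h$, $[m]=ik$, and
\[
  \|m-ik\|_h\le M,\qquad |\Re k-k_*|\le\tfrac14q_j^{-7},\qquad
  \|R\|_h\le\eps,\qquad 8B_j^2\eps\le1.
\]
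Then there is $g$ such that
\[
  \|g\|_{h-\sigma_j}\le2B_j\eps,\qquad
  \|R-(\partial+2m)g-g^2\|_{h-2\sigma_j}\le\eta_j\eps.
\]
If $m$ and $R$ depend holomorphically on parameters, then so does $g$.
\end{lemma}

\begin{proof}
Unmarked norms are those of $\cW_{h-\sigma_j}$. Write $m=ik+f^<+f^>$, where
$f^<$ contains the Fourier terms with $0<|n|<q_j$. Let $\phi$ be the
solution of $\partial\phi=2f^<$ with mean zero. Applying \eqref{eq:cf}
separately to $|n|<q_{j-1}$ and to $q_{j-1}\le|n|<q_j$ gives
$\|\phi\|\le\Phi_j$. Also $\|f^>\|\le Me^{-\sigma_jq_j}$.

Let $\Pi$ be the Fourier projection onto $|n|\le T_j$, and put
$\cG=(\partial+2ik)^{-1}\Pi$. By Lemma~\ref{lem:scales},
$\|\cG\|\le2q_j^7$. Hence $2\|\cG\|\,\|f^>\|\le1/2$ for large $j$, and the
operator
\[
  \mathcal Q=e^{-\phi}(1+2\cG f^>)^{-1}\cG e^{\phi}
\]
has norm at most $B_j$. Here functions act by multiplication. The map
$g\mapsto\mathcal Q(R-g^2)$ preserves the ball $\|g\|\le2B_j\eps$ and has
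Lipschitz constant at most $1/2$ there. Let $g$ be its fixed point. It
depends holomorphically on the data.

Put $Z=R-g^2$, $w=e^\phi g$, and $Y=e^\phi Z-2f^>w$. Then $w=\cG Y$ and
$\|w\|\le2\|\cG\|\,\|e^\phi Z\|$. Consequently
$\|Y\|\le2\|e^\phi Z\|\le4e^{\Phi_j}\eps$. Finally,
\[
  (\partial+2m)g=e^{-\phi}(\partial+2ik+2f^>)w
  =e^{-\phi}(\Pi Y+2f^>w)=Z-e^{-\phi}(1-\Pi)Y.
\]
The norm of $e^{-\phi}(1-\Pi)Y$ in $\cW_{h-2\sigma_j}$ is at most
$e^{\Phi_j-\sigma_jT_j}\|Y\|\le\eta_j\eps$.
\end{proof}

\subsection{Iteration with prescribed mean}

The point of the next statement is that the disc in $\lambda$ does not
shrink as $k$ approaches the real axis.

\begin{proposition}[Uniform continuation in the coupling]
\label{prop:continuation}
Let $k_*$ be nonresonant, and let $\lambda_*$ be real with
$|\lambda_*|<c\max(1,k_*)$. There are $\delta,h'>0$ with the following
property. For each $k\in k_*+i(0,\delta]$ there are holomorphic functions
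\[
  \lambda\mapsto E(k,\lambda)\in\CC,\qquad
  \lambda\mapsto m(k,\lambda)\in\cW_{h'}\qquad(|\lambda-\lambda_*|<\delta),
\]
bounded uniformly in $k$ and $\lambda$, which solve \eqref{eq:Riccati} with
$[m]=ik$ and $\Im m>0$ on $\T^2$.

The function $E(k,\lambda)$ is continuous in $k$. For real $\lambda$, it is
the unique point of $\CC_+$ at which $K(\cdot,\lambda)=k$, and it tends to
$E(k_*,\lambda)$ as $k\to k_*$.
\end{proposition}

\begin{proof}
Let $m_*\in\cW_h$ be given by Proposition~\ref{prop:real} at
$E_*=E(k_*,\lambda_*)$, and take $M=\|m_*-ik_*\|_h+1$. The \emph{residual}
of a pair $(m,E)$ is $\lambda V-E-\partial m-m^2$. Replacing $m$ by $m+g$
changes a residual $R$ into $R-(\partial+2m)g-g^2$.

On $\T^2$ set $\nu=1/(m_*-\overline{m_*})$. Since $\overline{m_*}$ also
solves \eqref{eq:Riccati}, we have $(-\partial+2m_*)\nu=1$. Hence
\begin{equation}
  [g]=[\nu(\partial+2m_*)g]\quad(g\in C^1(\T^2)),\qquad
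  [\nu]=-i\mu\quad\text{with }\mu>0.
  \label{eq:adjoint}
\end{equation}
We choose a large index $J$ and then a small $\eps>0$. We require that
Lemma~\ref{lem:step} apply for $j\ge J$, and that
\[
  2\sum_{j\ge J}\sigma_j\le\frac h2,\qquad
  64B_{j+1}^2\eta_j\le\min(1,\mu)\quad(j\ge J),\qquad 8B_J^2\eps\le1.
\]
Put $h_J=h$, $\eps_J=\eps$, and
\[
  h_{j+1}=h_j-2\sigma_j,\qquad \eps_{j+1}=\eta_j\eps_j,\qquad
  r_j=8B_j\eps_j.
\]
Then, for $j\ge J$,
\begin{equation}
  8B_j^2\eps_j\le1,\qquad r_j\le\tfrac14q_j^{-7},\qquad
  r_{j+1}\le\tfrac12r_j,\qquad r_{J+1}\le\tfrac18\mu\eps.
  \label{eq:bookkeeping}
\end{equation}
Let $D=\{|\lambda-\lambda_*|<\eps^2\}$ and $S=k_*+i[0,\mu\eps/8]$, and let
$U_j$ be the open $r_j$-neighborhood of $S$. For each $j>J$ we construct a
pair $(m^{(j)},E^{(j)})$, holomorphic in $(k,\lambda)\in U_j\times D$, with
$[m^{(j)}]=ik$ and with residual at most $\eps_j$ in $\cW_{h_j}$.

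\emph{First step.} For $|E-E_*|<2\eps/3$ and $\lambda\in D$, the residual
of $(m_*,E)$ is $(\lambda-\lambda_*)V-(E-E_*)$, of norm at most $\eps$.
Lemma~\ref{lem:step} gives a correction $g(E,\lambda)$. By
\eqref{eq:adjoint},
\[
  -i[m_*+g]=k_*+\mu(E-E_*)+O(\eta_J\eps+B_J^2\eps^2),
\]
where the implied constant depends only on $m_*$ and $V$. For $J$ large and
then $\eps$ small, the error is at most $\mu\eps/8$. Apply Rouch\'e's
theorem on $|E-E_*|=\eps/2$. For $|k-k_*|<\mu\eps/4$, the equation
$[m_*+g]=ik$ has exactly one root $E$ inside this circle. The root is
simple, hence holomorphic in $(k,\lambda)$. Substituting it into
$(m_*+g,E)$ defines $(m^{(J+1)},E^{(J+1)})$ on $U_{J+1}\times D$.

\emph{Later steps.} Apply Lemma~\ref{lem:step} to $m^{(j)}$ and its
residual. The correction $g_j(k,\lambda)$ satisfies $|[g_j]|\le r_j/4$. For
$k'\in U_{j+1}$, the disc $|k-k'|\le r_j/2$ lies in $U_j$. By Rouch\'e's
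theorem, it contains exactly one solution $k=\chi(k',\lambda)$ of
\[
  k-i[g_j(k,\lambda)]=k',
\]
and $\chi$ is holomorphic. Define $(m^{(j+1)},E^{(j+1)})$ at
$(k',\lambda)$ to be the value of $(m^{(j)}+g_j,E^{(j)})$ at
$(\chi(k',\lambda),\lambda)$. At every stage,
\begin{equation}
  |E^{(j)}-E_*|\le\eps,\qquad
  \|m^{(j)}-m_*\|_{h_j}\le\sum_{l\ge J}\frac{r_l}4\le4B_J\eps.
  \label{eq:uniform}
\end{equation}
We take $\eps$ so small that $4B_J\eps<\min(1,\min_{\T^2}\Im m_*)$. Then
$\|m^{(j)}-ik\|_{h_j}\le M$, and the induction continues.

\emph{The limit.} Fix $k\in S\setminus\{k_*\}$. Apply Montel's theorem to
$E^{(j)}$ and to each Fourier coefficient of $m^{(j)}$. By
\eqref{eq:uniform}, a subsequence converges in $\cW_{h/4}\times\CC$,
locally uniformly on $D$. The limit solves \eqref{eq:Riccati}, has mean
$ik$, obeys the bounds \eqref{eq:uniform} in $\cW_{h/4}$, and has positive
imaginary part. Take $h'=h/4$ and $\delta=\min(\eps^2,\mu\eps/8)$.

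For real $\lambda$, Lemma~\ref{lem:Weyl} and (F1) identify $E(k,\lambda)$
with the value at $k$ of the inverse of the conformal map
$K(\cdot,\lambda)$. It is therefore continuous in $k$, and Vitali's theorem
extends this continuity to complex $\lambda$. Finally, let $\lambda$ be
real and $k\to k_*$. By (F2), every limit point $E'$ of $E(k,\lambda)$
satisfies $K(E',\lambda)=k_*$. By (F1) it is real, so $E'=E(k_*,\lambda)$.
\end{proof}

\section{The mixed resonance coefficients}

\subsection{Poles of the perturbation series}

With $m=ik+f$, equation \eqref{eq:Riccati} becomes
\begin{equation}
  (\partial+2ik)f+f^2=\lambda V+k^2-E,\qquad [f]=0.
  \label{eq:formal}
\end{equation}
Comparing powers of $\lambda$ gives a unique formal solution
\[
  f=\sum_{l\ge1}f_l(k,\theta)\lambda^l,\qquad
  E=k^2+\sum_{l\ge2}E_l(k)\lambda^l.
\]
Each $f_l$ is a trigonometric polynomial in $\theta$. Each $E_l$ is a
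rational function whose poles are among the points $k_n=-\xi_n/2$.

For $s\ge1$ and $N\in sF\cap\Z^2$, define
\begin{equation}
  c_N=\sum_{\substack{n^1,\dots,n^s\in F\cap\Z^2\\ n^1+\dots+n^s=N}}
  \frac{v_{n^1}\cdots v_{n^s}}
  {\prod_{j=1}^{s-1}\zeta_j(\xi_N-\zeta_j)},\qquad
  \zeta_j=\xi_{n^1+\dots+n^j}.
  \label{eq:cN}
\end{equation}
Let the \emph{level} be the linear functional on $\R^2$ that equals $1$ on
$F$. The $j$th partial sum in \eqref{eq:cN} has level $j$, so no
denominator vanishes. Such sums over walks are the usual leading
coefficients of gap lengths; see \cite{BPS,DM}.

\begin{lemma}[First pole at a resonance]
\label{lem:pole}
Each $E_l$ has real coefficients. If $N\in sF\cap\Z^2$ and $c_N\ne0$, then
$E_{2s}$ has a simple pole at $k_N$, with residue $|c_N|^2/(4k_N)$.
\end{lemma}

\begin{proof}
Let $u$ be the formal series $\exp(\partial^{-1}f)$, divided by its mean.
Its Fourier coefficients satisfy $u_0=1$ and
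\[
  \bigl(E-(k+\xi_n)^2\bigr)u_n=\lambda\sum_{n'}v_{n-n'}u_{n'}.
\]
Repeatedly substituting the equations with $n\ne0$ into the one with $n=0$
gives the identity
\begin{equation}
  E=k^2+\sum_{l\ge2}\lambda^l\sum_{n^1,\dots,n^l}
  \frac{v_{n^1}\cdots v_{n^l}}
  {\prod_{j=1}^{l-1}\bigl(E-(k+\zeta_j)^2\bigr)}
  \label{eq:walks}
\end{equation}
in $\CC(k)[[\lambda]]$. The inner sum runs over walks that start at $0$ and
first return there at step $l$. Reversing a walk conjugates its numerator
and preserves its denominator. By induction, each $E_l$ has real
coefficients.

The denominator attached to a site $n\ne0$ has constant term
$-\xi_n(2k+\xi_n)$. At $k=k_N$ this equals $\xi_n(\xi_N-\xi_n)$, which
vanishes only if $n=N$. Every mode has level in $[-1,1]$, and $N$ has level
$s$. Thus a closed walk through $N$ has at least $2s$ steps. By induction,
$E_l$ is regular at $k_N$ for $l<2s$.

A closed walk through $N$ with exactly $2s$ steps consists of two walks
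from \eqref{eq:cN}, the second one reversed. Hence the singular part of
$E_{2s}$ at $k_N$ is
\[
  -\frac{|c_N|^2}{\xi_N(2k+\xi_N)}=\frac{|c_N|^2}{4k_N(k-k_N)}.\qedhere
\]
\end{proof}

\begin{proposition}[Dense nonvanishing]
\label{prop:dense}
Under hypothesis \textup{(a)} or \textup{(b)} of Theorem~\ref{thm:main},
the set $\{\xi_N:c_N\ne0\}$ is dense in $\R$.
\end{proposition}

The proof occupies the next two subsections. It uses the following
equidistribution theorem.

\begin{theorem}[Vinogradov; Kane]
\label{thm:primes}
Let $\beta$ be irrational, and let $\mathfrak c$ be a conjugacy class in
the Galois group $G$ of a finite Galois extension of $\Q$. As $p$ runs over
the primes with Frobenius class $\mathfrak c$, the sequence $\beta p$ is
uniformly distributed modulo one.
\end{theorem}

For abelian $G$, including the trivial group, this is Vinogradov's theorem
for primes in arithmetic progressions \cite{Vinogradov}. Kane's exponential
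sum estimate \cite{Kane} reduces the general case to that one. It shows
that, uniformly in $\beta$, the sum
\[
  \frac{|G|}{|\mathfrak c|}
  \sum_{p\le X,\ \mathrm{Frob}_p=\mathfrak c}e^{2\pi i\beta p}\log p
\]
depends, up to $o(X)$, only on the maximal abelian subextension and on the
image of $\mathfrak c$ in its Galois group.

\subsection{Algebraic frequencies}

Suppose that $\omega$ is algebraic and that (b) holds. Label the endpoints
$u,w$ of $F$ so that $|\xi_u|<|\xi_w|$. Then $\gamma=\xi_w/\xi_u$ is
algebraic and irrational, and $\gamma<-1$. For integers $p,r\ge1$,
\[
  c_{pu+rw}=v_u^pv_w^r\,\xi_u^{-2(p+r-1)}\,C_{p,r}(\gamma),
\]
where
\begin{equation}
  C_{p,r}(\gamma)=\sum_{\text{paths}}\ \prod_{(j,l)}
  \frac1{(j+l\gamma)\bigl(p-j+(r-l)\gamma\bigr)}.
  \label{eq:Cpr}
\end{equation}
The sum is over lattice paths from $(0,0)$ to $(p,r)$ with steps $(1,0)$
and $(0,1)$. The product is over the vertices of the path other than its
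two ends.

\begin{lemma}[Two surviving paths]
\label{lem:two-paths}
Let $p$ be a sufficiently large prime whose Frobenius class in the Galois
closure of $\Q(\gamma)$ is nontrivial. Then $C_{p,r}(\gamma)\ne0$ for
$1\le r<p$.
\end{lemma}

\begin{proof}
We may assume that $p$ is odd and divides neither the leading coefficient
nor the discriminant of the integral minimal polynomial of $\gamma$. Modulo
$p$, this polynomial has a root
$\tilde\gamma\in\overline{\mathbb F}_p\setminus\mathbb F_p$. Let
$\mathcal O\subset\Q(\gamma)$ be the localization of $\Z[\gamma]$ at the
kernel of $\gamma\mapsto\tilde\gamma$. For integers $j,l$, the element
$j+l\gamma$ is a unit of $\mathcal O$ unless $p$ divides both $j$ and $l$.

Since $1\le r<p$, a nonunit occurs in \eqref{eq:Cpr} only at the corners
$(p,0)$ and $(0,r)$. Each of these corners lies on exactly one path. The
two paths are exchanged by $(j,l)\mapsto(p-j,r-l)$, so they have the same
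weight $W$, where
\begin{equation}
  W^{-1}=p!\,(r-1)!\,\gamma^{r-1}
  \prod_{j=0}^{p-1}(j+r\gamma)\prod_{l=1}^{r-1}(p+l\gamma).
  \label{eq:W}
\end{equation}
Thus $pW$ is a unit, while the weight of every other path lies in
$\mathcal O$. It follows that $pC_{p,r}(\gamma)\in2pW+p\mathcal O$ is a
unit.
\end{proof}

Now $\xi_{pu+rw}=\xi_w(p/\gamma+r)$. Let $I\subset\R$ be a bounded open
interval. By Theorem~\ref{thm:primes}, there are arbitrarily large primes
as in Lemma~\ref{lem:two-paths}, and integers $r$, with
$\xi_w(p/\gamma+r)\in I$. Since $r=p/|\gamma|+O(1)$ and $|\gamma|>1$,
eventually $1\le r<p$. This proves Proposition~\ref{prop:dense} for
algebraic $\omega$.

\subsection{Transcendental frequencies}

In this case the edge may carry any number of modes. We reduce
\eqref{eq:cN} to a coefficient of a power of a polynomial.

\begin{lemma}[Coefficients of powers]
\label{lem:powers}
Let $y$ be a real irrational number. Let $P(z)=\sum_\tau b_\tau z^\tau$ be
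a polynomial over a field of characteristic zero, with nonzero terms of
exponent both smaller and larger than $y$. Then the numbers $t-sy$ for
which $z^t$ occurs in $P^s$ are dense in $\R$.
\end{lemma}

\begin{proof}
Let $t_0$ and $t_3$ be the smallest and largest exponents of $P$, and let
$t_1<y<t_2$ be consecutive exponents. Put
\[
  \beta_1=\frac{y-t_1}{t_3-y},\qquad
  \beta_2=\frac{t_2-y}{y-t_0},\qquad
  \beta_*=\frac{t_2-t_1}{t_3-t_0}.
\]
The numbers $\beta_1,\beta_2$ are positive and irrational. The rational
number $\beta_*$ is their average with weights proportional to $t_3-y$ and
$y-t_0$. Hence one of them is strictly smaller than $\beta_*$. After
reversing the polynomial if necessary, we may assume $\beta_1<\beta_*$.

Let $I$ be a bounded open interval. By Theorem~\ref{thm:primes} with
trivial $G$, there are arbitrarily large primes $p$, and integers $r$, with
$(t_3-y)(r-p\beta_1)\in I$. For large $p$ we have $0<r<\beta_*p$. Take
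\[
  s=p+r,\qquad t=pt_1+rt_3.
\]
Then $t-sy=(t_3-y)(r-p\beta_1)\in I$.

The coefficients of $P$ and $(b_{t_1}b_{t_3})^{-1}$ generate a finitely
generated domain of characteristic zero. Only finitely many primes are
invertible in such a ring. For large $p$, it therefore maps to a field of
characteristic $p$, where
\[
  P(z)^s=\sum_\tau b_\tau^p\,z^{p\tau}P(z)^r.
\]
The term with index $\tau$ can contribute to $z^t$ only if
\[
  0\le p(\tau-t_1)\le r(t_3-t_0)<p(t_2-t_1).
\]
The only such exponent of $P$ is $t_1$. The coefficient of $z^t$ thus
reduces to $b_{t_1}^pb_{t_3}^r\ne0$.
\end{proof}

Suppose that $\omega$ is transcendental. Write the lattice points of $F$ as
$u+\tau d$ with $0\le\tau\le\ell$, and put $a_\tau=v_{u+\tau d}$. Then
$a_0a_\ell\ne0$. The number $y=-\xi_u/\xi_d$ lies in $(0,\ell)$. It is
transcendental because $u$ and $d$ are linearly independent. Moreover,
\begin{equation}
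  \xi_{su+td}=\xi_d(t-sy).
  \label{eq:edge-frequency}
\end{equation}

Extend the degree absolute value of $\Q(y)$ to a non-Archimedean absolute
value $|\cdot|_*$ on $\CC$. It is trivial on $\Q$, and $|y|_*>1$. The upper
convex hull of the points $(\tau,\log|a_\tau|_*)$ with $a_\tau\ne0$ has a
side whose endpoints have abscissas $\tau'<y<\tau''$. Choose nonzero
$\alpha,\beta\in\CC$ such that
$\alpha\beta^{\tau'}a_{\tau'}=\alpha\beta^{\tau''}a_{\tau''}=1$. Then
$|\alpha\beta^\tau a_\tau|_*\le1$ for every $\tau$. Let $P$ be the image of
$\sum_\tau\alpha\beta^\tau a_\tau z^\tau$ over the residue field. That
field has characteristic zero, and $P$ has the exponents $\tau'$ and
$\tau''$.

Let $N=su+td$. By \eqref{eq:edge-frequency}, each denominator in
\eqref{eq:cN} has the form
\[
  \zeta_j(\xi_N-\zeta_j)=(\xi_dy)^2\,j(s-j)\,(1+\epsilon),\qquad
  |\epsilon|_*<1.
\]
Therefore
\[
  \alpha^s\beta^t(\xi_dy)^{2(s-1)}\bigl((s-1)!\bigr)^2c_N
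\]
lies in the valuation ring and reduces to the coefficient of $z^t$ in
$P^s$. Lemma~\ref{lem:powers} and \eqref{eq:edge-frequency} now complete
the proof of Proposition~\ref{prop:dense}.

\section{Passage to the spectrum}

\subsection{An analytic local sum rule}

Fix nonresonant numbers $k_1<k_2$, and let $\Lambda$ be the real interval
$|\lambda|<c\max(1,k_1)$. For $\lambda\in\Lambda$, define
\begin{equation}
  \cA(\lambda)=\cA_{k_1,k_2}(\lambda)
  =\int_{E(k_1,\lambda)}^{E(k_2,\lambda)}L(E,\lambda)\,dE.
  \label{eq:action}
\end{equation}

\begin{proposition}[Analyticity]
\label{prop:analytic}
The function $\cA$ is real-analytic on $\Lambda$.
\end{proposition}

\begin{proof}
Fix $\lambda_*\in\Lambda$. Apply Proposition~\ref{prop:continuation} at
$k_1$ and at $k_2$, with a common $\delta$. For $j=1,2$, the functions
\[
  z_j(\lambda)=E(k_j+i\delta,\lambda),\qquad
  Z_j(\lambda)=(k_j+i\delta)z_j(\lambda)
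  -i\int_0^\delta E(k_j+it,\lambda)\,dt
\]
are holomorphic near $\lambda_*$.

Let $\lambda$ be real, and let $\Psi$ be a primitive of $K(\cdot,\lambda)$
on $\CC_+$. By (F2), it is continuously differentiable up to the boundary.
Since $K(E(k,\lambda),\lambda)=k$,
\[
  \frac d{dk}\bigl(kE(k,\lambda)-\Psi(E(k,\lambda))\bigr)=E(k,\lambda).
\]
Integration from $k_j$ to $k_j+i\delta$ gives
\[
  \Psi(E(k_j,\lambda))=\Psi(z_j)-Z_j+k_jE(k_j,\lambda).
\]
The last term is real. Hence
\begin{equation}
  \cA(\lambda)=\Im\left(\int_{z_1(\lambda)}^{z_2(\lambda)}K(E,\lambda)\,dE
  +Z_1(\lambda)-Z_2(\lambda)\right),
  \label{eq:sum-rule}
\end{equation}
where the integral is taken along a straight segment. For complex $\lambda$
near $\lambda_*$, this segment stays in a compact subset of $\CC_+$. The
expression in parentheses is therefore holomorphic near $\lambda_*$.
\end{proof}

\subsection{Nonvanishing}

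\begin{proposition}[Nontriviality]
\label{prop:nonzero}
Under hypothesis \textup{(a)} or \textup{(b)}, the function $\cA$ is not
identically zero.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:continuation} with $\lambda_*=0$, and let
$\Gamma$ be the polygonal path
\[
  k_1\to k_1+i\delta\to k_2+i\delta\to k_2.
\]
On its horizontal side, $|2k+\xi_n|\ge2\delta$ for every $n$. There the
system
\[
  f=(\partial+2ik)^{-1}\bigl(\lambda V-f^2+[f^2]\bigr),\qquad E=k^2-[f^2]
\]
has a small solution in $\cW_1\times\CC$ by contraction. This solution is
holomorphic for $\lambda$ in a disc independent of $k$, and
$\Im(ik+f)>0$. For real $\lambda$, Lemma~\ref{lem:Weyl} applies to it.

Thus, for every nonreal $k\in\Gamma$, we have a solution of
\eqref{eq:formal} that is holomorphic and uniformly bounded on a fixed disc
about $\lambda=0$. For real $\lambda$, its energy $E(k,\lambda)$ is given
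by the inverse of $K(\cdot,\lambda)$. At $\lambda=0$ the Weyl function is
constant, so $f=0$. Since $\partial+2ik$ is injective, the Taylor
coefficients of $E(k,\lambda)$ are the functions $E_l(k)$ of Section~4.

Suppose that $\cA\equiv0$. Since $L$ is continuous and nonnegative,
$K(\cdot,\lambda)$ is real on $[E(k_1,\lambda),E(k_2,\lambda)]$ for all
small real $\lambda$. Let $Q$ be a real polynomial, and let $\Psi_Q$ be a
primitive of $Q(K(\cdot,\lambda))$. Then
\[
  \int_\Gamma Q'(k)E(k,\lambda)\,dk
  =\Bigl(Q(k)E(k,\lambda)-\Psi_Q(E(k,\lambda))\Bigr)\Big|_{k=k_1}^{k=k_2}
\]
is real. Taking Taylor coefficients shows that $\int_\Gamma Q'E_l\,dk$ is
real for every $l$.

The rational function $E_l$ has real coefficients and real poles, and it is
regular at $k_1$ and $k_2$. Closing $\Gamma$ by its reflection, we obtain
\[
  0=\Im\int_\Gamma Q'E_l\,dk
  =-\pi\sum_{k_1<k<k_2}\operatorname{Res}_k(Q'E_l).
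\]
Since $Q$ is arbitrary, no $E_l$ has a pole in $(k_1,k_2)$. This
contradicts Lemma~\ref{lem:pole} and Proposition~\ref{prop:dense}.
\end{proof}

\subsection{Proof of the main theorem}

Choose a countable dense set $\mathcal K\subset(0,\infty)$ of nonresonant
numbers. For each pair $k_1<k_2$ in $\mathcal K$,
Propositions~\ref{prop:analytic} and~\ref{prop:nonzero} show that
$\cA_{k_1,k_2}$ has only isolated zeros in $|\lambda|<c\max(1,k_1)$. Let
$\cE$ be the union of these zero sets. It is countable.

Let $\lambda\notin\cE$. Suppose that $\Sigma_\lambda$ contains an open
interval $I$ on which
\begin{equation}
  |\lambda|<c\max(1,\rho(E)).
  \label{eq:range}
\end{equation}
By (F3), $\rho$ maps $I$ homeomorphically onto an open interval. The
energies with rotation number in $\mathcal K$ are thus dense in $I$. By
Proposition~\ref{prop:real} and continuity, $L=0$ on $I$. Choosing
$k_1<k_2$ in $\mathcal K\cap\rho(I)$ gives $\cA_{k_1,k_2}(\lambda)=0$,
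contrary to $\lambda\notin\cE$.

If $|\lambda|<c$, then \eqref{eq:range} holds at every energy, so
$\Sigma_\lambda$ is nowhere dense. It has no isolated points, by (F3). If
$|\lambda|\ge c$, then (F4) gives \eqref{eq:range} for $E>C\lambda^2$,
where $C=c^{-2}+c^{-1}\|V\|_\infty$. This proves (i) and (ii).

The modes of \eqref{eq:Mathieu} are the four vertices $(\pm1,0)$ and
$(0,\pm1)$ of a square, so (b) holds for every irrational $\omega$. This
completes the proof of Theorem~\ref{thm:main}.\qed

\section{Independent low-order verification}

The following two computations are not needed for the proof. They check the
normalization of the sum rule and the congruence in
Lemma~\ref{lem:two-paths}.

First, consider the periodic potential $2\lambda\cos(2k_0x)$. To leading
order, in the gap near $k_0^2$,
\[
  L=\frac{\sqrt{\lambda^2-(E-k_0^2)^2}}{2k_0},
  \qquad\text{so that}\qquad \int L\,dE=\frac{\pi\lambda^2}{4k_0}.
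\]
The contour identity with $Q(k)=k$ gives $\cA=-\Im\int_\Gamma E\,dk$. Its
quadratic term is $\pi\lambda^2\operatorname{Res}_{k_0}E_2$. The residue is
$1/(4k_0)$, as in Lemma~\ref{lem:pole}, so the two values agree.

Second, summing the four paths in \eqref{eq:Cpr} for $(p,r)=(3,1)$ gives
\[
  3C_{3,1}(\gamma)=\frac{2+4\gamma}{\gamma(1+\gamma)(2+\gamma)^2},
  \qquad\text{while}\qquad
  6W=\frac{2+\gamma}{\gamma(1+\gamma)(2+\gamma)^2}
\]
by \eqref{eq:W}. These rational functions agree modulo $3$, as predicted.
The zero of $C_{3,1}$ at $\gamma=-1/2$ also shows that the sums
\eqref{eq:Cpr} can cancel completely.

\section{Conclusion}

At every irrational frequency, the quasi-periodic Mathieu equation has
Cantor spectrum for all but countably many small couplings. The analytic
part of the proof needs an arithmetic condition only on two rotation
numbers, and we are free to choose them. The algebraic part shows that a
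dense family of mixed resonances survives cancellation.

It remains open whether the exceptional set contains any nonzero coupling,
whether hypothesis (b) can be dropped for algebraic $\omega$, and whether
the conclusion extends to low energies at large coupling.

\end{document}
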